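\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\R}{\mathbb R}
\newcommand{\af}{\mathfrak a}
\newcommand{\Np}{N^+_{>0}}
\newcommand{\Nm}{N^-_{>0}}
\newcommand{\Sg}{\mathcal S}
\newcommand{\pw}[2]{\langle d#1\wedge d#2\rangle}

\begin{document}

\title[The Goldman form on Hitchin components and positive representations]{The Goldman symplectic form on Hitchin components and spaces of positive representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

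\begin{abstract}
Let $S$ be a closed, oriented, hyperbolic surface and let $G$ be any split real semisimple group of adjoint type. For every maximal geodesic lamination on $S$, we parameterize the $G$-Hitchin component by a convex polyhedral cone on which the Goldman symplectic form has explicit constant coefficients. For a pants decomposition, this gives explicit global Darboux coordinates that include the lengths of the pants curves. Both statements were known for $G=\PGL_n(\R)$. We deduce them from a parameterization of all $\Theta$-positive representations of $\pi_1(S)$ by noncommutative shears, together with a local formula for the Goldman form in these parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed, connected, oriented, hyperbolic surface $S$ of genus $g$, and write $\Gamma=\pi_1(S)$. Let $G$ be the group of real points of a split semisimple group of adjoint type. Composing the holonomy of $S$ with the principal homomorphism $\mathrm{PSL}_2(\R)\to G$ gives a point of $\Hom(\Gamma,G)/G$, whose connected component is the \emph{Hitchin component} $\Hit_G(S)$. It is a real-analytic cell of dimension $(2g-2)\dim G$ \cite{Hit}, and it carries Goldman's symplectic form $\omega$ \cite{Gol}.

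For Teichm\"uller space, $\omega$ is constant in Fenchel--Nielsen coordinates by Wolpert \cite{Wol}, and in shear coordinates by S\"ozen and Bonahon \cite{SB}. Darboux coordinates for $\PGL_3(\R)$ are due to Kim \cite{Kim} and Choi, Jung and Kim \cite{CJK}. For $\PGL_n(\R)$, Bonahon and Dreyer \cite{BD1,BD2} parameterized the Hitchin component by a polyhedral cone, given a maximal geodesic lamination. When the lamination has finitely many leaves, Sun and Zhang \cite{SZ} proved that $\omega$ is constant in the version of these coordinates introduced by Sun, Wienhard and Zhang \cite{SWZ}, and obtained global Darboux coordinates. Bonahon, S\"ozen and Zeybek \cite{BSZ} then computed $\omega$ for $\PGL_n(\R)$ and an arbitrary maximal lamination.

For other groups, coordinates are available on surfaces with punctures: see \cite{FG,GS} for split groups and \cite{AGRW,KR} for maximal symplectic representations. On closed surfaces, the cataclysms studied by Pfeil \cite{Pf} and Jung \cite{Jung} deform an Anosov representation along a lamination, but in general they reach only some of the tangent directions. In this article we treat every split group and every maximal lamination on a closed surface, and then every group with a $\Theta$-positive structure in the sense of Guichard and Wienhard \cite{GW2}.

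\subsection{Statement of results}
Let $\af$ be a Cartan subspace, with simple roots $\alpha_1,\dots,\alpha_r$, open Weyl chamber $\af^+$ and opposition involution $\iota=-w_0$. Let $\langle\cdot,\cdot\rangle$ be the invariant form on $\mathfrak g$ that is used to define $\omega$. Choose a reduced word $w_0=s_{i_1}\cdots s_{i_m}$, and let $\beta_k:=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. For $t\in\R^m$, set
\[\vartheta(t):=-\sum_kt_k\beta_k^\vee\in\af,\qquad \varpi(t):=\frac12\sum_{j<k}\langle\beta_j^\vee,\beta_k^\vee\rangle\,dt_j\wedge dt_k.\]
Choose $K\subset\{1,\dots,m\}$ containing exactly one position of each letter of the word, and let $V:=\{t\in\R^m:t_k=0\text{ for }k\in K\}$.

Let $\lambda$ be a maximal geodesic lamination with a trivalent train track neighborhood, and mark one corner of each of the $4g-4$ triangles of $S\setminus\lambda$. Each switch $s$ lies at a corner of a triangle; there, a left branch $e_1$ and a right branch $e_2$ merge into a branch $e_0$. Let $\mathscr W$ be the vector space of all assignments of a vector $t_T\in V$ to each triangle $T$ and a vector $x_e\in\af$ to each oriented branch $e$, such that
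\[x_{\bar e}=\iota x_e\quad\text{and}\quad x_{e_0}=x_{e_1}+\vartheta_s+x_{e_2}.\]
Here $\vartheta_s=\vartheta(t_T)$ if $s$ lies at the marked corner of $T$, and $\vartheta_s=0$ otherwise.

\begin{thm}\label{thm:A}
For every split $G$ and every maximal geodesic lamination $\lambda$, there is a real-analytic diffeomorphism from $\Hit_G(S)$ to an open convex polyhedral cone $\mathscr C\subset\mathscr W$, under which
\begin{equation}\label{eq:A}
\omega=\frac12\sum_s\Big(\pw{x_{e_1}}{x_{e_2}}+\pw{(x_{e_1}-x_{e_2})}{\vartheta_s}\Big)-\sum_T\varpi(t_T).
\end{equation}
In particular, the constant vector fields on $\mathscr C$ are commuting Hamiltonian vector fields.
\end{thm}

The switch terms in \eqref{eq:A} have the same shape as those found in \cite{BSZ} for $\PGL_n(\R)$. Lusztig's parameters $t_T$ take the place of the triple ratios.

Our second result is Wolpert's formula for all split groups. For an oriented closed curve $c$, let $\Lambda_c([\rho])\in\af^+$ be the Jordan projection of $\rho(c)$.

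\begin{thm}\label{thm:B}
For every pants decomposition of $S$, there is a real-analytic diffeomorphism
\[\big((\Lambda_c,\tau_c)_c,(p_{P,k},q_{P,k})_{P,k}\big):\Hit_G(S)\to(\af^+\times\af)^{3g-3}\times\R^{2(m-r)(2g-2)},\]
indexed by the pants curves $c$, the pairs of pants $P$ and the $k\notin K$, such that
\[\omega=\sum_c\pw{\tau_c}{\Lambda_c}+\sum_P\sum_{k\notin K}dp_{P,k}\wedge dq_{P,k}.\]
These coordinates are the linear functions \eqref{eq:tau} and \eqref{eq:pq} on $\mathscr W$, and $p_{P,k},q_{P,k}$ depend only on the restriction of the representation to $\pi_1(P)$.
\end{thm}

Now let $G$ be the group of real points of any adjoint semisimple group with a $\Theta$-positive structure. This includes the split groups, the Hermitian groups of tube type, the indefinite orthogonal groups and an exceptional family \cite{GW2}. The $\Theta$-positive representations are discrete and faithful, and they fill out connected components of $\Hom(\Gamma,G)$ \cite{GLW,BGLPW}.

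In this setting, $t_T$ is replaced by an element $u_T$ of the positive unipotent semigroup. The vectors $x_e$ and $\vartheta_s$ are replaced by elements $\sigma(e)$ and $\theta_s$ of an open subgroup $L_+$ of the Levi factor, and $\mathscr C$ is replaced by the space $\mathscr Y$ of \emph{contracting weight systems} $(u,\sigma)$; see Definition \ref{def:weights}. For $G$-valued functions, we write
\[[a|b]:=\tfrac12\langle a^{-1}da\wedge db\,b^{-1}\rangle,\qquad[a|b|c]:=[a|b]+[ab|c].\]

\begin{thm}\label{thm:C}
For every maximal geodesic lamination, the space of conjugacy classes of $\Theta$-positive representations $\Gamma\to G$ is homeomorphic to $\mathscr Y/L_+^{4g-4}$. The pullback of the Goldman form to $\mathscr Y$ is
\begin{equation}\label{eq:C}
\omega=\sum_s[\sigma(e_1)|\theta_s|\sigma(e_2)]-\sum_T[u_T|v_T^{-1}],
\end{equation}
where $v_T$ is the last factor in the Bruhat decomposition \eqref{eq:bruhat} of $u_T$.
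\end{thm}

The space $\mathscr Y$ may be singular, and \eqref{eq:C} is meant along every smooth family in $\mathscr Y$. Every real-analytic family of positive representations lifts locally to such a family, by Theorem \ref{thm:param}.

\begin{remark}
Global Darboux coordinates do not exist in the generality of Theorem \ref{thm:C}. Up to a constant, $\omega$ is the K\"ahler form of the moduli space of Higgs bundles. Some smooth components of maximal representations into $\mathrm{SO}_0(2,3)$ contain symmetric powers of a curve as compact complex submanifolds \cite{Col}, so $\omega$ is not exact on them.
\end{remark}

\subsection{Proof strategy}
We write the holonomy across a branch as an infinite product of unipotent elements, one for each triangle crossed, times an element of $L_+$. Such products are the slithering maps of Bonahon and Dreyer \cite{BD2}. They also appear in the abelianization of Gaiotto, Moore and Neitzke \cite{GMN}, which Fenyes \cite{Fen} carried out along laminations for $\mathrm{SL}_2$. To show that every contracting weight system gives a positive representation, we use the nested diamonds of \cite{GLW}.

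To compute $\omega$, we use \v Severa's central extension \cite{Sev} of the group of $G$-valued functions by $2$-forms; see \cite{BK} for a related computation on punctured surfaces. The key point is that the infinite products converge in this extension. The $2$-form that a product accumulates then appears once at each end of its branch, with opposite signs, and so it never needs to be evaluated. What remains is one term for each switch and one for each triangle.

Sections \ref{sec:features} and \ref{sec:top} contain the Lie-theoretic and topological preliminaries. Sections \ref{sec:construct} and \ref{sec:param} construct the two directions of the parameterization. Theorems \ref{thm:C} and \ref{thm:A} are proved in Section \ref{sec:form}, and Theorem \ref{thm:B} in Section \ref{sec:darboux}.

\section{Features of positive representations}\label{sec:features}

Until Section \ref{sec:split}, $G\subset\mathrm{GL}(\mathfrak g)$ is as in Theorem \ref{thm:C}.

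\subsection{Positive semigroups}
Let $P^\pm=LN^\pm$ be the opposite parabolic subgroups given by $\Theta$, and let $\infty$ and $0$ be the flags in $G/P^+$ fixed by $P^+$ and $P^-$ respectively. We use the following facts from \cite{GW2}, which are due to Lusztig \cite{Lus} in the split case. There is an open semigroup $\Np\subset N^+$ with $1$ in its closure, and there is an involution $w\in G$ that conjugates $P^+$ to $P^-$, such that if $\Nm:=w(\Np)^{-1}w$, then
\[D:=\Np\cdot0=\Nm\cdot\infty\]
is a connected component of the set of flags transverse to both $0$ and $\infty$. One can take $w$ in the $\Theta$-principal $\mathrm{PSL}_2(\R)$. The set
\[D^*:=wD=(\Np)^{-1}\cdot0=(\Nm)^{-1}\cdot\infty\]
is another such component.

Let $L_+$ be the stabilizer of $D$ in $L$. It is open in $L$, it normalizes $N^\pm_{>0}$, and it is normalized by $w$. Let $\Sg$ be the closed semigroup generated by $\Np$, $\Nm$ and $L_+$; it is invariant under $a\mapsto wa^{-1}w$. For $x\in D$, write $x=u_x\cdot0=v_x\cdot\infty$ with $u_x\in\Np$ and $v_x\in\Nm$. The following properties are in the spirit of \cite[Sections 2 and 3]{GLW}.

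\begin{lem}\label{lem:semigroup}\
\begin{enumerate}
\item For $x,z\in D$, we have $z\in u_xD$ if and only if $x\in v_zD$. This defines an open, transitive relation $x\prec z$.
\item Every element of $\Sg$ maps $D$ into $D$ and preserves $\prec$.
\item If $u\in\Np$, $v\in\Nm$, $a\in\Sg$, and $a\cdot0$ is transverse to $\infty$, then $uav\overline D\subset D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The connected set $v_zD$ consists of flags transverse to $\infty$ and $z$, and it accumulates at $0\in u_zD^*$. Hence $v_zD\subset u_zD^*$, and symmetrically $u_xD\subset v_xD^*$. Now note that $x\in u_zD^*$ is equivalent to $z\in u_xD$, and $z\in v_xD^*$ is equivalent to $x\in v_zD$.

(2) For the generators, this is clear from one of the two descriptions of $\prec$. If $a_k\to a$, write $ax=a_k(a_k^{-1}ax)$ and use that $D$ and $\prec$ are open.

(3) Each $x\in D$ is transverse to each $y\in D^*$, because $\Np$ is a semigroup. The same holds for $x\in\overline D$: write $x=hx'$ with $x'\in D$ and $h$ so close to $1$ that $h^{-1}y\in D^*$. By (2), $\Sg^{-1}$ preserves $D^*$, so $(uav)^{-1}\cdot0\in D^*$. The flag $a^{-1}\cdot\infty$ lies in $\overline{D^*}$ and is transverse to $0$, so it equals $n^{-1}\cdot\infty$ for some $n$ in the closure of $\Nm$. Since the semigroup is open, $nv\in\Nm$, and thus $(uav)^{-1}\cdot\infty\in D^*$. Hence $uav\overline D$ is a subset of $\overline D$ whose flags are transverse to $0$ and $\infty$, so it lies in $D$.
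\end{proof}

Every $u\in\Np$ has a unique Bruhat decomposition
\begin{equation}\label{eq:bruhat}
u=v'\,\theta^{-1}w\,v\qquad(v,v'\in N^-,\ \theta\in L),
\end{equation}
because $u\cdot0$ is transverse to $0$. From $v'\cdot\infty=u\cdot0$ and $v^{-1}\cdot\infty=u^{-1}\cdot0$, we get $v,v'\in\Nm$. Also, $\theta^{-1}$ sends $wv\cdot\infty\in D^*$ to $v'^{-1}\cdot\infty\in D^*$, so $\theta\in L_+$. Set
\[b_1:=u,\qquad b_2:=wv^{-1}w\,\theta,\qquad b_3:=wv'^{-1}w.\]
Then $b_j=n_j\theta_j$ with $n_j\in\Np$ and $(\theta_1,\theta_2,\theta_3)=(1,\theta,1)$, and
\begin{equation}\label{eq:triangle}
b_1w\,b_2w\,b_3w=1.
\end{equation}

\subsection{Positive representations and their frames}
A tuple of flags is \emph{positive} if it is a $G$-translate of $(\infty,0,x_1,\dots,x_k)$ with $x_1\prec\dots\prec x_k$ in $D$. This property passes to subtuples and is invariant under cyclic permutations \cite{GW2,GLW}. A representation $\rho:\Gamma\to G$ is \emph{positive} if there is a $\rho$-equivariant map, from a non-empty invariant subset of $\partial\Gamma$ to $G/P^+$, that sends counterclockwise tuples to positive tuples. We use the following known results.

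\begin{thm}\label{thm:known}
Let $\rho$ be a positive representation.
\begin{enumerate}
\item \cite[Theorem A]{GLW} $\rho$ is $\Theta$-Anosov, and its limit map $\xi_\rho:\partial\Gamma\to G/P^+$ is positive.
\item \cite{KLP,CZZ} If $\gamma_k\to x$ and $\gamma_k^{-1}\to y$ in $\partial\Gamma$, then $\rho(\gamma_k)Z\to\xi_\rho(x)$, locally uniformly on the set of flags $Z$ transverse to $\xi_\rho(y)$.
\item \cite{GW1}, \cite[Section 6]{BCLS}, \cite{CZZ} The map $\xi_\rho$ depends continuously on $\rho$, and it is H\"older with locally uniform constants. For a real-analytic family of representations, the limit maps extend holomorphically to a complex neighborhood of the parameter, with uniform H\"older constants.
\end{enumerate}
Moreover, if $G$ is split, then every Hitchin representation is positive \cite[Theorem 1.15]{FG}.
\end{thm}

For an oriented geodesic $\ell$ in $\widetilde S$, let $\ell^-$ and $\ell^+$ be its backward and forward endpoints, and let $\bar\ell$ be its reverse. Define $\Fr(\ell)$ to be the set of $f\in G$ such that $f\cdot(\infty,0)=(\xi_\rho(\ell^+),\xi_\rho(\ell^-))$, and $\xi_\rho(x)\in fD$ for all $x$ in the open arc to the right of $\ell$.

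\begin{lem}\label{lem:frames}
The set $\Fr(\ell)$ is a left coset of $L_+$, it is a locally H\"older function of $\ell$, and $\Fr(\bar\ell)=\Fr(\ell)w$. Suppose that $\ell$ and $\ell'$ have the same forward endpoint or the same backward endpoint $x$. Let $U$ be the element of the unipotent radical of the stabilizer of $\xi_\rho(x)$ that carries the two flags of $\ell$ to those of $\ell'$. Then $U\Fr(\ell)=\Fr(\ell')$.
\end{lem}

\begin{proof}
Since $D$ is a connected component, the condition $\xi_\rho(x)\in fD$ holds on the whole arc once it holds at one point. So $\Fr(\ell)$ is a coset, and $\ell\mapsto\Fr(\ell)$ is a continuous lift of a locally H\"older map through the covering $G/L_+\to G/L$.

Let $\ell'$ run from a point to the right of $\ell$ to $\ell^+$. Take $f\in\Fr(\ell)$ and write $\xi_\rho(\ell'^-)=fu\cdot0$ with $u\in\Np$. The positivity of quadruples gives $fu\in\Fr(\ell')$, which proves the last claim for forward endpoints. Also, $\xi_\rho(\ell^-)\in fuD^*$, so $\Fr(\bar\ell')=\Fr(\ell')w$. As $\ell'$ is arbitrary, this identity holds in general, and the claim for backward endpoints follows.
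\end{proof}

\subsection{The Goldman symplectic form}
Consider a smooth family of representations parameterized by a manifold $M$. A tangent vector $Z$ to $M$ gives the cocycle $\gamma\mapsto d\rho(\gamma)(Z)\,\rho(\gamma)^{-1}$. Then $\omega(Z,Z')$ is the cup product of the two cocycles, formed with $\langle\cdot,\cdot\rangle$ and evaluated on $[S]$. For $\mathfrak g$-valued $1$-forms, our convention is
\[\langle\mu\wedge\nu\rangle(Z,Z')=\langle\mu(Z),\nu(Z')\rangle-\langle\mu(Z'),\nu(Z)\rangle.\]
In particular, $\langle\mu\wedge\mu\rangle=0$.

Following \cite{Sev}, we give $C^\infty(M,G)\times\Omega^2(M)$ the group law
\[(a,\mu)(b,\nu)=(ab,\ \mu+\nu+[a|b]),\]
and we write $\hat a:=(a,0)$. Then $\hat a^{-1}=\widehat{a^{-1}}$. Since $\mathfrak n^\pm$ is orthogonal to $\mathfrak p^\pm$, we have the following rule.
\begin{itemize}
\item[($\ast$)] $\hat a\hat b=\widehat{ab}$ if one of $a,b$ is constant, or if one takes values in $P^\pm$ and the other in $N^\pm$, with the same sign.
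\end{itemize}
In particular, $\hat a\hat n\hat a^{-1}=\widehat{ana^{-1}}$ if $n$ takes values in $N^\pm$ and $a$ takes values in $L$ or $Lw$.

The next lemma is a form of the polygon formula of \cite{Sev}.

\begin{lem}\label{lem:cells}
Suppose that the family of representations is the holonomy of a smooth family of flat $G$-connections on a finite cell decomposition of $S$. Lift the label of each oriented edge to the extension, in any way such that opposite edges get inverse lifts. The counterclockwise product around each face is then of the form $(1,\mu)$, and $\omega$ is the sum of these forms $\mu$.
\end{lem}

\begin{proof}
Each edge is traversed once in each direction, so the sum does not depend on the lifts. It is also unchanged when an edge is subdivided or a face is cut by a new edge. Hence we may assume that the decomposition is simplicial and that each label $h$ is lifted to $\hat h$.

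Write $h(p,q)=f(p)^{-1}f(q)$, where $f$ is an equivariant $G$-valued function on the vertices in $\widetilde S$ that equals $1$ at a base vertex. Then
\[\nu(p,q):=df(q)f(q)^{-1}-df(p)f(p)^{-1}\]
is an equivariant simplicial cocycle that represents the class of $d\rho\,\rho^{-1}$. A counterclockwise triangle $pqr$ contributes $[h(p,q)|h(q,r)]=\frac12\langle\nu(p,q)\wedge\nu(q,r)\rangle$. This expression is alternating in $p,q,r$, so the sum over all triangles is the skew-symmetrization of the simplicial formula for the cup product. It equals $\omega$ because $\omega$ is skew-symmetric.
\end{proof}

\section{Topological constructions}\label{sec:top}

\subsection{Train tracks}
Fix $\lambda$ and a trivalent train track neighborhood of it; see \cite{PH} or \cite[Section 1.2]{BSZ}. The neighborhood is a union of rectangles, the \emph{branches}, foliated by \emph{ties} transverse to $\lambda$. Its $12g-12$ switches are in bijection with the corners of the triangles of $S\setminus\lambda$. We use the same words for the lifts of these objects to $\widetilde S$, where a leaf crosses a branch at most once.

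A \emph{side} is a boundary leaf of a triangle, oriented so that the triangle lies to its right. Label the sides of each triangle $T$ by $\ell_j=\ell_j(T)$, $j\in\mathbb Z/3$, so that $\ell_j^+=\ell_{j+1}^-$. We call this vertex \emph{corner $j$}, and we arrange that corner $2$ is the marked one.

Let $s$ be the switch at corner $j$ of the triangle $T_s$. Orient the branches at $s$ towards that corner, so that $e_1$ on the left and $e_2$ on the right merge into $e_0$. The rightmost leaf in $e_1$ is $\ell_j$, and the leftmost leaf in $e_2$ is $\bar\ell_{j+1}$.

For an oriented branch $e$ in $\widetilde S$, orient the leaves that cross $e$ in the direction of $e$. Let $\ell_e$ and $\ell'_e$ be the leftmost and rightmost of them, so that $\bar\ell_e$ and $\ell_e'$ are sides. Let $\Delta(e)$ be the set of triangles between $\ell_e$ and $\ell'_e$, ordered from left to right. At a switch,
\[\Delta(e_0)=\Delta(e_1)\sqcup\{T_s\}\sqcup\Delta(e_2).\]
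The spike of $T_s$ that starts at $s$ runs through a sequence of branches $e^{(0)}=e_0,e^{(1)},\dots$, as do the two leaves that bound it. We say that $T_s$ has \emph{depth} $d$ in $e^{(d)}$ and in its reverse. Each $T\in\Delta(e)$ crosses $e$ in exactly one spike. Since $\Gamma$ acts freely on branches, $\Delta(e)$ has at most $12g-12$ triangles of each depth.

Below, $C>0$ and $\epsilon\in(0,1)$ denote constants that are independent of the depth.

\begin{lem}\label{lem:close}
If two leaves cross $e$ and no triangle of depth less than $d$ lies between them, then their endpoints are $C\epsilon^d$-close in a fixed visual metric.
\end{lem}

\begin{proof}
Follow the two leaves from $e$ in either direction. If they part at a switch $s$ after $j$ further branches, then $T_s$ lies between them and has depth $j$ in $e$. So they share $d$ further branches in each direction. Thus they stay a bounded distance apart for a length at least proportional to $d$ in each direction, which gives the estimate.
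\end{proof}

\subsection{A cell decomposition of $S$}
Take the cell decomposition dual to the train track, and blow up each of its vertices into a triangle. The resulting decomposition $\mathbb X$ has the following cells.
\begin{itemize}
\item There is a vertex for each side.
\item There is an edge from $\ell_j$ to $\ell_{j+1}$ for each corner, and an edge from $\bar\ell_e$ to $\ell_e'$ across each oriented branch $e$. Reversing $e$ reverses this edge.
\item Each triangle gives a face, whose boundary $\ell_1,\ell_2,\ell_3$ runs clockwise.
\item Each switch gives a quadrilateral. Its counterclockwise boundary crosses $e_1$, follows the edge of the corner, crosses $e_2$, and returns across $e_0$.
\end{itemize}

\subsection{Infinite products}
Let $(a_i)$ be a family in $G$ indexed by a countable linearly ordered set, with $\sum\|a_i-1\|<\infty$. The finite ordered subproducts and their inverses are uniformly bounded. They converge to a limit $\prod a_i$ as the finite subset exhausts the index set, and this limit is multiplicative when the index set is cut into two intervals.

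\begin{lem}\label{lem:reverse}
If $p_i:=\prod_{j<i}a_j$, then $\prod a_i$ equals the product of the elements $p_ia_ip_i^{-1}$ taken in the reverse order.
\end{lem}

\begin{proof}
For a finite subset $J$, with partial products $p_i^J$ taken over $J$, the identity telescopes. Replacing $p_i^J$ by $p_i$ causes a total error of at most $C\sup_i\|p_i^J-p_i\|\sum\|a_i-1\|$, which tends to $0$.
\end{proof}

\section{From weight systems to positive representations}\label{sec:construct}

\subsection{Weight systems}
Suppose that each triangle $T$ in $S$ is given an element $u_T\in\Np$. If $s$ is the switch at corner $j$ of $T$, let $b_s=n_s\theta_s$ be the element $b_j$ that \eqref{eq:bruhat} associates to $u_T$.

\begin{definition}\label{def:weights}
A \emph{weight system} consists of elements $u_T\in\Np$, one for each triangle in $S$, and $\sigma(e)\in L_+$, one for each oriented branch in $S$, such that
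\begin{equation}\label{eq:weights}
\sigma(\bar e)=w\sigma(e)^{-1}w,\qquad\sigma(e_0)=\sigma(e_1)\theta_s\sigma(e_2).
\end{equation}
For consecutive oriented branches, define
\begin{align*}
\phi(e_1,e_0)&=1,&\phi(e_2,e_0)&=\sigma(e_2)\sigma(e_0)^{-1},\\
\phi(\bar e_0,\bar e_2)&=1,&\phi(\bar e_0,\bar e_1)&=\sigma(\bar e_0)\sigma(\bar e_1)^{-1}.
\end{align*}
If an oriented leaf runs through $e^{(0)},e^{(1)},\dots$, let $\phi_d:=\phi(e^{(0)},e^{(1)})\cdots\phi(e^{(d-1)},e^{(d)})$. The weight system is \emph{contracting} if $\Ad(\phi_d)^{-1}\to0$ on $\mathfrak n^+$ for every such sequence. We denote the space of contracting weight systems by $\mathscr Y$.
\end{definition}

By \eqref{eq:weights}, we have $\phi(e_2,e_0)=(\sigma(e_1)\theta_s)^{-1}$ and
\begin{equation}\label{eq:phirev}
\phi(\bar e',\bar e)=(\sigma(e')w)^{-1}\phi(e,e')^{-1}\sigma(e)w.
\end{equation}

Let $\mathcal I$ be the compact set of pairs formed by a point of $\lambda$ on the middle tie of a branch in $S$ and an orientation of the leaf through that point. Each $\phi_d$ is a locally constant function on $\mathcal I$. So for a contracting system, there is a finite list of words in the branches such that every sequence above begins with one of them, and along each of them $\|\Ad(\phi_d)^{-1}|_{\mathfrak n^+}\|<\frac12$. Cutting a sequence into such words gives
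\begin{equation}\label{eq:uniform}
\|\Ad(\phi_d)^{-1}|_{\mathfrak n^+}\|\le C\epsilon^d.
\end{equation}
Since only finitely many strict inequalities were used, \eqref{eq:uniform} holds uniformly on a complex neighborhood of $(u,\sigma)$, whether or not \eqref{eq:weights} is imposed.

\subsection{The holonomy of a weight system}
Fix $(u,\sigma)\in\mathscr Y$. For $T\in\Delta(e)$, define $n(e,T)$ as follows. If the spike of $T=T_s$ runs through $e^{(0)}=e_0,e^{(1)},\dots$, set
\begin{equation}\label{eq:n}
\begin{aligned}
n(e^{(d)},T)&:=\phi_d^{-1}\,\sigma(e_1)n_s\sigma(e_1)^{-1}\,\phi_d\in\Np,\\
n(\bar e,T)&:=(\sigma(e)w)^{-1}n(e,T)^{-1}\sigma(e)w\in\Nm\qquad(e=e^{(d)}).
\end{aligned}
\end{equation}
The second identity is symmetric in $e$ and $\bar e$. Together with \eqref{eq:phirev}, this shows that at every switch, for either direction of the spike,
\begin{equation}\label{eq:nswitch}
n(e_0,T)=\phi(e_i,e_0)^{-1}n(e_i,T)\phi(e_i,e_0)\qquad(T\in\Delta(e_i),\ i=1,2).
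\end{equation}
By \eqref{eq:uniform}, $\|n(e,T)-1\|\le C\epsilon^d$ if $T$ has depth $d$, uniformly on a complex neighborhood of $(u,\sigma)$. Therefore
\[H(e):=\Big(\prod_{T\in\Delta(e)}n(e,T)\Big)\sigma(e)\]
converges, and it is the restriction of a real-analytic function of $(u,\sigma)$. Moving the factors in $L_+$ to the right by means of \eqref{eq:n} and \eqref{eq:nswitch}, we get
\begin{equation}\label{eq:H}
H(\bar e)=wH(e)^{-1}w,\qquad H(e_1)\,b_s\,H(e_2)=H(e_0).
\end{equation}

Label the edge of $\mathbb X$ across $e$ by $wH(e)$, and the edge of a corner by $b_sw$. By \eqref{eq:triangle} and \eqref{eq:H}, this is a flat connection. Hence there are a representation $\rho$ and a $\rho$-equivariant map $f$ from the sides in $\widetilde S$ to $G$, unique up to the action of $G$, with
\begin{equation}\label{eq:f}
f(\ell_{j+1})=f(\ell_j)b_jw,\qquad f(\ell'_e)=f(\bar\ell_e)wH(e).
\end{equation}
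For a leaf $\ell$ crossing $e$, set
\[F_e(\ell):=f(\bar\ell_e)w\prod_{T\in\Delta(e),\,T<\ell}n(e,T).\]
The computation that gave \eqref{eq:H}, applied to partial products, gives
\begin{equation}\label{eq:F}
F_{\bar e}(\bar\ell)=F_e(\ell)\sigma(e)w,\qquad F_{e'}(\ell)=F_e(\ell)\phi(e,e'),\qquad F_e(\ell_e')\sigma(e)=f(\ell_e'),
\end{equation}
where $e'$ follows $e$ along $\ell$. So the coset $F(\ell):=F_e(\ell)L_+$ depends only on the oriented leaf $\ell$. Moreover, $F(\bar\ell)=F(\ell)w$, and $f(\ell)\in F(\ell)$ if $\ell$ is a side. By \eqref{eq:f} and \eqref{eq:triangle}, for every $h\in F(\ell_j)$ there are $u\in\Np$ and $v\in\Nm$ with
\begin{equation}\label{eq:turn}
F(\bar\ell_{j+1})=huL_+,\qquad F(\bar\ell_{j-1})=hvL_+,\qquad u\cdot0=v\cdot\infty.
\end{equation}

\subsection{Positivity of the holonomy}
The following lemma is used in both directions of the parameterization.

\begin{lem}\label{lem:dynamics}
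Let $\rho$ be a positive representation and let $(u,\sigma)$ be a weight system. Let $F_e(\ell)\in G$ be a $\rho$-equivariant family that is bounded for each $e$ and satisfies $F_{e'}(\ell)=F_e(\ell)\phi(e,e')$. Then $(u,\sigma)$ is contracting if and only if $F_e(\ell)\cdot\infty=\xi_\rho(\ell^+)$ for all $e$ and $\ell$.
\end{lem}

\begin{proof}
Let $\ell$ run through $e^{(0)},e^{(1)},\dots$ and put $h:=F_{e^{(0)}}(\ell)$. Choose $\gamma_d\in\Gamma$ that carry branches from a fixed finite set to $e^{(d)}$. Then $\gamma_d\to\ell^+$, and
\[h\phi_d=\rho(\gamma_d)k_d\]
with $k_d$ bounded in $G$. Every subsequence has a further subsequence along which $k_d\to k$ and $\gamma_d^{-1}\to y$. We apply Theorem \ref{thm:known}(2) along it.

If the system is contracting, then by duality $\Ad(\phi_d)\to0$ on $\mathfrak n^-$, so $\phi_dZ\to\infty$ for all $Z$ transverse to $0$. Choose such a $Z$ with $kZ$ transverse to $\xi_\rho(y)$. Applying both sides to $Z$ gives $h\cdot\infty=\xi_\rho(\ell^+)$ in the limit.

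Conversely, suppose that $h\cdot\infty=\xi_\rho(\ell^+)$. For $n\in N^+$, the flag $hn\cdot0$ is transverse to $\xi_\rho(\ell^+)$, so $\phi_d^{-1}n\cdot0\to k^{-1}\xi_\rho(y)$. Taking $n=1$ shows that this limit is $0$. Hence $\phi_d^{-1}n\phi_d\to1$.
\end{proof}

\begin{prop}\label{prop:positive}
The holonomy $\rho$ of any $(u,\sigma)\in\mathscr Y$ is positive. Furthermore, $F(\ell)\cdot(\infty,0)=(\xi_\rho(\ell^+),\xi_\rho(\ell^-))$ for every leaf $\ell$, and $f(\ell)\in\Fr(\ell)$ for every side $\ell$.
\end{prop}

\begin{proof}
Write $\ell\le\ell'$ if the right half-plane of $\ell$ contains that of $\ell'$.

\emph{Step 1: If $\ell\le\ell'$, then $F(\ell)^{-1}F(\ell')\subset\Sg$.} This is clear if both leaves cross one oriented branch, because every $n(e,T)$ lies in $\Sg$. In general, cut a geodesic segment from $\ell$ to $\ell'$ into short pieces. Nearby leaves cross a common branch, and so do any two boundary leaves of a triangle. The first and last leaves that meet each piece therefore form a finite chain from $\ell$ to $\ell'$, in which consecutive leaves cross a common oriented branch.

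\emph{Step 2: There are leaves $\ell_*\le\ell_*'$ with $F(\ell_*')\overline D\subset F(\ell_*)D$.} Some $\Delta(e)$ is infinite, because spikes are infinite. By summability, it contains triangles $T<T'$ such that the product $a$ of the $n(e,\cdot)$ strictly between them is close to $1$. Then $a\cdot0$ is transverse to $\infty$. Let $\bar\ell_{j+1}(T)\le\ell_i(T')$ be the leaves of $T$ and $T'$ that face each other, and set $\ell_*:=\ell_j(T)$ and $\ell_*':=\bar\ell_{i-1}(T')$. By \eqref{eq:turn}, $F(\ell_*)^{-1}F(\ell'_*)$ meets $\Np L_+aL_+\Nm$. Now apply Lemma \ref{lem:semigroup}(3).

\emph{Step 3: An equivariant map.} Let $x_0$ be the endpoint of a geodesic ray that is dense in $T^1S$. It has trivial stabilizer and is not an endpoint of a leaf. By density, there are $\gamma_k\in\Gamma$ such that $x_0$ lies to the right of $\gamma_k\ell_*'$ and the right half-planes of $\gamma_k\ell_*$ shrink to $x_0$. After passing to a subsequence, the compact sets $F(\gamma_k\ell_*')\overline D$ are nested by Step 1. Choose $\xi(x_0)$ in their intersection, and extend $\xi$ equivariantly to $\Gamma x_0$. By Steps 1 and 2,
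\[\xi(x)\in F(\ell)D\quad\text{whenever $x\in\Gamma x_0$ lies to the right of $\ell$.}\]

\emph{Step 4: The map $\xi$ is positive.} Let $x,y\in\Gamma x_0$ lie to the right of $\ell$, with $x$ between $\ell^-$ and $y$. The leaves $\ell'\ge\ell$ that have $x$ and $y$ on their right form a compact, totally ordered set. Its maximal element is not a limit of leaves from the right, so it is a side $\ell_j$. By maximality, $x$ lies to the right of $\bar\ell_{j-1}$ and $y$ lies to the right of $\bar\ell_{j+1}$. With $h,u,v$ as in \eqref{eq:turn}, Step 3 gives $h^{-1}\xi(x)\in vD$ and $h^{-1}\xi(y)\in uD$. Thus
\[h^{-1}\xi(x)\prec u\cdot0\prec h^{-1}\xi(y).\]
By Step 1 and Lemma \ref{lem:semigroup}(2), the relation $h^{-1}\xi(x)\prec h^{-1}\xi(y)$ also holds for $h\in F(\ell)$. Every finite subset of $\Gamma x_0$ lies to the right of some leaf, so $\xi$ is positive.

Hence $\rho$ is positive. Lemma \ref{lem:dynamics}, applied to $\ell$ and $\bar\ell$, identifies $F(\ell)\cdot(\infty,0)$. For a side $\ell_j$, it follows from \eqref{eq:turn} that the flag at the opposite vertex lies in $f(\ell_j)D$. So $f(\ell_j)\in\Fr(\ell_j)$.
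\end{proof}

\section{The parameterization of positive representations}\label{sec:param}

A \emph{framing} of a positive representation $\rho$ is an equivariant choice of an element $f_T\in\Fr(\ell_1(T))$ for each triangle $T$ in $\widetilde S$. The group $L_+^{4g-4}$ acts simply transitively on the framings of $\rho$. By Proposition \ref{prop:positive}, each $(u,\sigma)\in\mathscr Y$ determines a conjugacy class $\Psi(u,\sigma)$ of framed positive representations, with $f_T=f(\ell_1(T))$.

\begin{thm}\label{thm:param}
The map $\Psi$ is a homeomorphism from $\mathscr Y$ to the space of conjugacy classes of framed positive representations. Both $\Psi$ and its inverse take real-analytic families to real-analytic families.
\end{thm}

\begin{proof}
We construct an inverse $\Phi$. Let $(\rho,(f_T))$ be a framed positive representation.

\emph{The triangle weights.} Define $u_T\in\Np$ by $\xi_\rho(\ell_2^+)=f_Tu_T\cdot0$. Set $f(\ell_1):=f_T$ and $f(\ell_{j+1}):=f(\ell_j)b_jw$, which is consistent by \eqref{eq:triangle}. In the notation of \eqref{eq:bruhat}, $f(\ell_2)=f_Tu_Tw$ and $f(\ell_3)=f_Tv'w$. So $f(\ell_j)\in\Fr(\ell_j)$ for all $j$, by Lemma \ref{lem:frames}.

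\emph{The branch weights.} For $T\in\Delta(e)$, let $k_T\le k_T'$ be the two leaves of $T$ that cross $e$. Let $U(e,T)$ be the unipotent element of Lemma \ref{lem:frames} that takes $\Fr(k_T)$ to $\Fr(k'_T)$. By Lemma \ref{lem:close} and H\"older continuity, $\|U(e,T)-1\|\le C\epsilon^d$ if $T$ has depth $d$. For a leaf $\ell$ crossing $e$, let $\Sigma_e(\ell)$ be the product of the $U(e,T)$ over $T<\ell$, in decreasing order, and set
\[F_e(\ell):=\Sigma_e(\ell)f(\bar\ell_e)w.\]

We claim that $F_e(\ell)\in\Fr(\ell)$. The triangles $T<\ell$ of depth less than $d$ leave at most $Cd+1$ gaps between $\ell_e$ and $\ell$. By Lemmas \ref{lem:close} and \ref{lem:frames}, the values of $\Fr$ at the two ends of a gap are $C\epsilon^d$-close in $G/L_+$. All subproducts lie in a compact subset of $G$. So the product over these triangles sends $\Fr(\ell_e)$ to within $C(d+1)\epsilon^d$ of $\Fr(\ell)$, and the claim follows as $d\to\infty$.

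We may therefore define $\sigma(e)\in L_+$ by $F_e(\ell_e')\sigma(e)=f(\ell_e')$. Since $U(\bar e,T)=U(e,T)^{-1}$, we have $F_{\bar e}(\bar\ell)=F_e(\ell)\sigma(e)w$. Taking $\ell=\ell_e$ gives $\sigma(\bar e)=w\sigma(e)^{-1}w$.

At a switch $s$ at corner $j$, we have $F_{e_0}=F_{e_1}$ on the leaves of $e_1$, and $U(e_0,T_s)f(\ell_j)=f(\ell_j)n_s$. Hence
\[F_{e_0}(\bar\ell_{j+1})=f(\ell_j)n_s\sigma(e_1)^{-1}=F_{e_2}(\bar\ell_{j+1})(\sigma(e_1)\theta_s)^{-1}.\]
It follows that $F_{e_0}=F_{e_2}\cdot(\sigma(e_1)\theta_s)^{-1}$ on all the leaves of $e_2$. At the rightmost leaf, this reads $\sigma(e_0)=\sigma(e_1)\theta_s\sigma(e_2)$. So $(u,\sigma)$ is a weight system and \eqref{eq:F} holds. By Lemma \ref{lem:dynamics}, $(u,\sigma)$ is contracting. Set $\Phi(\rho,(f_T)):=(u,\sigma)$.

\emph{The identity $\Psi\circ\Phi=\mathrm{id}$.} Consider the elements $F_e(k_T)^{-1}U(e,T)F_e(k_T)$. For $(e,T)=(e_0,T_s)$, this element is $\sigma(e_1)n_s\sigma(e_1)^{-1}$. By \eqref{eq:F}, these elements transform along a spike and under reversal as in \eqref{eq:n}, so they equal $n(e,T)$. Lemma \ref{lem:reverse}, applied to the $U(e,T)^{-1}$, then gives $F_e(\ell_e')=f(\bar\ell_e)w\prod n(e,T)$. So $f$ satisfies \eqref{eq:f}, and $\Psi(u,\sigma)$ is the class of $(\rho,(f_T))$.

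\emph{The identity $\Phi\circ\Psi=\mathrm{id}$.} Start from $(u,\sigma)\in\mathscr Y$, with $f$ and $F_e$ as in Section \ref{sec:construct}. By Proposition \ref{prop:positive}, $\Phi$ recovers the $u_T$, and hence $f$. The element $F_e(k_T)n(e,T)F_e(k_T)^{-1}$ lies in the unipotent radical attached to the common endpoint of $k_T$ and $k_T'$, and it carries the flags of $k_T$ to those of $k'_T$. So it equals $U(e,T)$. By Lemma \ref{lem:reverse}, the two definitions of $F_e$ agree, and $\Phi$ recovers $\sigma$.

\emph{Regularity.} We saw that $H(e)$ is real-analytic, which settles $\Psi$. By Theorem \ref{thm:known}(3), the bound on $U(e,T)$ is locally uniform in $\rho$, and it holds on a complex neighborhood of the parameter of a real-analytic family. This settles $\Phi$.
\end{proof}

Forgetting the framing, we obtain the first statement of Theorem \ref{thm:C}.

\section{The Goldman form in the weight parameters}\label{sec:form}

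\subsection{The general formula}
\begin{proof}[Proof of \eqref{eq:C}]
Consider a smooth family in $\mathscr Y$. We lift $H(e)$ to the central extension by setting
\[\widetilde H(e):=\Big(\prod_{T\in\Delta(e)}\hat n(e,T)\Big)\hat\sigma(e).\]
To see that this converges, note that the $2$-form component of a finite product $\hat a_1\cdots\hat a_k$ is
\[\frac12\sum_{i<j}\langle\nu_i\wedge\nu_j\rangle,\qquad\nu_i:=\Ad(a_1\cdots a_{i-1})(da_i\,a_i^{-1}).\]
The bound on $n(e,T)$ holds on a complex neighborhood, so Cauchy's estimates bound its derivatives by $C\epsilon^d$ at depth $d$, locally uniformly. By dominated convergence, both components of the finite subproducts converge together with their derivatives. Identities between finite subproducts therefore pass to the limit.

By ($\ast$), the identities \eqref{eq:n} and \eqref{eq:nswitch} remain true when each $n(\cdot,\cdot)$, $n_s$, $\sigma(\cdot)$, $\theta_s$ and $w$ is given a hat, and $\hat b_s=\hat n_s\hat\theta_s$. Repeating the derivation of \eqref{eq:H}, we get $\widetilde H(\bar e)=\hat w\widetilde H(e)^{-1}\hat w$ and
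\begin{align*}
\widetilde H(e_1)\,\hat b_s\,\widetilde H(e_2)&=\Big(\prod_{T\in\Delta(e_0)}\hat n(e_0,T)\Big)\hat\sigma(e_1)\hat\theta_s\hat\sigma(e_2)\\
&=\widetilde H(e_0)\cdot\big(1,[\sigma(e_1)|\theta_s|\sigma(e_2)]\big).
\end{align*}
For a triangle, ($\ast$) and \eqref{eq:bruhat} give
\[\hat b_1\hat w\,\hat b_2\hat w\,\hat b_3\hat w=\hat u\hat v^{-1}\cdot\widehat{w\theta v'^{-1}}=\big(1,[u|v^{-1}]\big).\]
Now apply Lemma \ref{lem:cells} to $\mathbb X$, with the lifts $\hat w\widetilde H(e)$ and $\hat b_s\hat w$. The first relation shows that opposite edges have inverse lifts. The products above run counterclockwise around the quadrilaterals and clockwise around the triangles, which gives \eqref{eq:C}.
\end{proof}

\subsection{Split groups}\label{sec:split}
From now on, $G$ is split and $P^\pm$ are Borel subgroups. Then $L_+=\exp\af$. Let $X_i,Y_i$ be Chevalley generators, and let $\dot s_i$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in the $i$-th root $\mathrm{SL}_2$. We take $w=\dot s_{i_1}\cdots\dot s_{i_m}$. This element does not depend on the reduced word, and it is an involution because $G$ is adjoint. By \cite{Lus},
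\[t\mapsto u(t):=\exp(\mathrm e^{t_1}X_{i_1})\cdots\exp(\mathrm e^{t_m}X_{i_m})\]
is a real-analytic diffeomorphism from $\R^m$ to $\Np$.

\begin{lem}\label{lem:lusztig}
In the decomposition \eqref{eq:bruhat} of $u=u(t)$, we have $\theta=\exp\vartheta(t)$ and $[u|v^{-1}]=\varpi(t)$.
\end{lem}

\begin{proof}
Let $a_k:=\exp(t_k\alpha_{i_k}^\vee)\dot s_{i_k}$ and $y_k:=\exp(\mathrm e^{-t_k}Y_{i_k})$. A computation in $\mathrm{SL}_2$ gives $\exp(\mathrm e^{t_k}X_{i_k})=y_ka_ky_k$. This identity also holds with hats, because its terms depend on the single variable $t_k$, and a $2$-form in one variable is zero. By ($\ast$), $\hat u=\prod_k\hat y_k\hat a_k\hat y_k$.

We claim that the product of the first $k$ factors is $\hat v'\hat a_1\cdots\hat a_k\hat v$, for some $N^-$-valued functions $v$ and $v'$. Assume this for $k-1$. Write $vy_k=yv''$, where $y$ lies in the root group of $-\alpha_{i_k}$ and $v''$ lies in the subgroup generated by the other negative root groups. Then $a_k^{-1}v''a_k\in N^-$. Since the word is reduced, the successive conjugates of $y$ by $a_{k-1},\dots,a_1$ also lie in $N^-$. So by ($\ast$) we may move $\hat y$ to the left of $\hat a_1\cdots\hat a_{k-1}$, and $\hat v''$ to the right of $\hat a_k$. This proves the claim.

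Moving the constants $\dot s_{i_k}$ to the right gives
\[\hat a_1\cdots\hat a_m=\Big(\prod_k\widehat{\exp(t_k\beta_k^\vee)}\Big)\hat w=\big(\exp(-\vartheta(t))w,\ \varpi(t)\big).\]
Hence $\hat u\hat v^{-1}=(v'\exp(-\vartheta(t))w,\ \varpi(t))$, which proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Replacing $f_T$ by $f_T\exp Z$ changes $t_k$ to $t_k-\alpha_{i_k}(Z)$. So each positive representation has a unique framing for which every $u_T$ equals $u(t_T)$ with $t_T\in V$, and this framing varies real-analytically. Write $\sigma(e)=\exp x_e$. By Lemma \ref{lem:lusztig}, the relations \eqref{eq:weights} become the equations that define $\mathscr W$. By Theorem \ref{thm:param}, the conjugacy classes of positive representations thus correspond to the set $\mathscr C\subset\mathscr W$ of contracting systems.

The function $\psi:=\log\phi_1:\mathcal I\to\af$ is locally constant and depends linearly on the point of $\mathscr W$. Its Birkhoff sums, for the map that sends a point of $\mathcal I$ to the next one along its leaf, are the $\log\phi_d$. We claim that the system is contracting if and only if
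\begin{equation}\label{eq:cone}
\int_{\mathcal I}\psi\,d\mu\in\af^+\quad\text{for every invariant probability measure }\mu.
\end{equation}
Necessity follows from \eqref{eq:uniform}. If the system is not contracting, then along some orbit, some $\alpha_i(\log\phi_d)$ is bounded above on a subsequence. Any limit $\mu$ of the corresponding empirical measures violates \eqref{eq:cone}.

The invariant measures are the transverse measures on the orientation cover of $\lambda$. Only finitely many of them are ergodic, up to scale; see \cite{Kat} and \cite[Section 8]{BD2}. So $\mathscr C$ is defined by finitely many strict linear inequalities.

In particular, $\mathscr C$ is connected. Its image contains $\Hit_G(S)$ by Theorem \ref{thm:known}, and so it equals $\Hit_G(S)$. The correspondence is real-analytic in both directions by Theorem \ref{thm:param}. Finally,
\[[\exp x|\exp y|\exp z]=\tfrac12\big(\pw xy+\pw xz+\pw yz\big)\]
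for $\af$-valued functions $x,y,z$. Together with Lemma \ref{lem:lusztig}, this turns \eqref{eq:C} into \eqref{eq:A}.
\end{proof}

The proof allows each triangle to have its own reduced word and its own set $K$. We use this freedom next.

\section{Darboux coordinates on $\Hit_G(S)$}\label{sec:darboux}

\subsection{Choice of lamination and train track}
Fix a pants decomposition. In each pair of pants $P$, add three leaves that join the boundary components in pairs. We make them spiral around each boundary component in the direction that keeps $P$ on the left. They cut $P$ into two triangles $T_P$ and $T_P'$, each with one corner at each boundary component. Choose a boundary component of $P$, and mark the corners of both triangles there.

Build the train track neighborhood from thin collars of the pants curves and thin strips around the spiraling leaves. Each spiraling leaf has a branch of its own, and each pants curve $c$ is covered by four branches. Call one of the four $e_c$. By choosing how far each spike is left open, we arrange the following for both orientations of $c$. Let $P$ be the pair of pants to the left of $c$. Starting from $e_c$ and moving along $c$, one meets first the switch of $T_P$, then the switch of $T'_P$, and then the branch opposite to $e_c$. At each of these two switches, the branch of a spiraling leaf merges from the left.

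For $T_P$, use the word $(i_1,\dots,i_m)$ and the parameters $t\in V$. For $T_P'$, use the word $(i_m^*,\dots,i_1^*)$, where $\alpha_{i^*}=\iota\alpha_i$, and number its positions backwards. The root at position $k$ is then again $\beta_k$, because
\[s_{i_m^*}\cdots s_{i_{k+1}^*}\alpha_{i_k^*}=-w_0s_{i_m}\cdots s_{i_{k+1}}\alpha_{i_k}=\beta_k.\]
So $T_P'$ has parameters $t'\in V$, its marked corner has weight $\vartheta(t')$, and its $2$-form is $-\varpi(t')$.

\subsection{The coordinates}
For an oriented pants curve $c$ with $P$ on its left, let $x_c$ be the weight of $e_c$. Let $z_c$ and $y_c$ be the weights of the branches that merge from the left at the switches of $T_P$ and $T_P'$ respectively. Define
\begin{equation}\label{eq:tau}
\tau_c:=x_c-\tfrac12(y_c+\iota y_{\bar c}).
\end{equation}
For a pair of pants $P$, let $z_P:=z_c$, where $c$ is its marked boundary component, and let $\bar t:=\frac12(t+t')$. For $k\notin K$, define
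\begin{equation}\label{eq:pq}
q_{P,k}:=t_k-t_k',\qquad p_{P,k}:=\frac12\Big\langle\beta_k^\vee,\ -z_P+\bar t_k\beta_k^\vee+2\sum_{j>k}\bar t_j\beta_j^\vee\Big\rangle.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix an oriented pants curve $c$. Let $a$ and $a'$ be the values of $\vartheta_s$ at the switches of $T_P$ and $T'_P$ to its left, and drop the subscript $c$ from $x,y,z$. By \eqref{eq:F} and equivariance, $\rho(c)$ is conjugate to the product of the $\phi$ over one period of $c$. The two switches to the right of $c$ contribute $1$ to this product. Hence
\[\Lambda_c=-(y+a'+z+a),\qquad\Lambda_{\bar c}=\iota\Lambda_c.\]
The ergodic measures on $\mathcal I$ are carried by the oriented pants curves. So by \eqref{eq:cone}, $\mathscr C$ is defined by the conditions $\Lambda_c\in\af^+$.

The triples $(x_{e_1},\vartheta_s,x_{e_2})$ at the two switches to the left of $c$ are $(z,a,x)$ and $(y,a',z+a+x)$. Their terms in \eqref{eq:A} add up to
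\begin{equation}\label{eq:side}
\tfrac12\pw{(x-y)}{\Lambda_c}+\tfrac12\big\langle d\big(z+\tfrac12(a+a')\big)\wedge d(a-a')\big\rangle.
\end{equation}
Since $x_{\bar c}=\iota x_c$ and $\iota$ is an isometry, the first terms of \eqref{eq:side} for $c$ and $\bar c$ add up to $\pw{\tau_c}{\Lambda_c}$.

The second term of \eqref{eq:side} vanishes unless $c$ is the marked boundary component of $P$. In that case $a=\vartheta(t)$ and $a'=\vartheta(t')$, so the term equals
\[\frac12\sum_kd\Big\langle\beta_k^\vee,\ -z_P+\sum_j\bar t_j\beta_j^\vee\Big\rangle\wedge d(t_k-t_k').\]
The two triangles in $P$ contribute
\[-\varpi(t)+\varpi(t')=\frac12\sum_kd\Big\langle\beta_k^\vee,\ \sum_{j>k}\bar t_j\beta_j^\vee-\sum_{j<k}\bar t_j\beta_j^\vee\Big\rangle\wedge d(t_k-t_k').\]
The sum of these two forms is $\sum_{k\notin K}dp_{P,k}\wedge dq_{P,k}$. This proves the formula for $\omega$.

We have listed
\[2r(3g-3)+2(m-r)(2g-2)=(2g-2)(2m+r)=\dim\mathscr W\]
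linear functions on $\mathscr W$. They span $\mathscr W^*$ because $\omega$ is non-degenerate, so they form a coordinate system. The description of $\mathscr C$ above gives its image.

Finally, the branch with weight $z_P$ contains a single leaf. So $t$, $t'$ and $z_P$ are determined by the flags at the vertices of two adjacent lifts of $T_P$ and $T_P'$. These are the attracting flags of peripheral elements of $\pi_1(P)$, so $p_{P,k}$ and $q_{P,k}$ depend only on $\rho|_{\pi_1(P)}$.
\end{proof}

\begin{cor}
The functions $\alpha_i(\Lambda_c)$ and $q_{P,k}$ form a completely integrable system on $\Hit_G(S)$ whose Hamiltonian flows are complete. Moreover, $(\Hit_G(S),\omega)$ is real-analytically symplectomorphic to the standard $\R^{(2g-2)\dim G}$.
\end{cor}

\begin{proof}
The flows translate the coordinates $\tau_c$ and $p_{P,k}$, which are unconstrained. For the second claim, let $l_i:=\alpha_i(\Lambda_c)>0$, and let $\tau_i$ be the pairing of $\tau_c$ with the $i$-th fundamental coweight. Then $\pw{\tau_c}{\Lambda_c}=\sum_id(l_i\tau_i)\wedge d\log l_i$, and each pair $(l_i\tau_i,\log l_i)$ ranges over $\R^2$.
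\end{proof}

\end{document}
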